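\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nm}{\mathrm{Nm}\,}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Log}{Log}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

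\title{Computing the elliptic curves of given conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cost of listing all elliptic curves over $\Q$ of a given conductor $N$. The best running time we know of in the literature is $O(N^{2+\eps})$, and it comes from linear algebra in a space of modular forms. We give a deterministic algorithm which runs, unconditionally, in time $O(N^{4/3+\eps})$ for every $N$, and in time $O(N^{1+\eps})$ for almost all $N$. The table of all curves of conductor at most $X$ is obtained in time $O(X^{2+\eps})$, and in expected time $O(X^{1+\eps})$ under the $abc$ conjecture. For prime $N$ we give an unconditional probabilistic algorithm which takes time $O(N^{5/6+\eps})$, apart from writing down the answer. The main step is an algorithm for cubic Thue--Mahler equations whose running time is singly exponential in the number of primes and nearly linear in the number of digits of the solutions.
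\end{abstract}
\maketitle

\section{Introduction}

Let $N$ be a positive integer, and let $\EE(N)$ be the set of isomorphism classes of elliptic curves over $\Q$ of conductor $N$. It is finite by a theorem of Shafarevich. Each class has a unique equation
\begin{equation}\label{short}
Y^2=X^3+a_4X+a_6,\qquad a_4,a_6\in\Z,
\end{equation}
for which no prime $p$ satisfies both $p^4|a_4$ and $p^6|a_6$. By computing $\EE(N)$ we mean writing down a provably complete list of these equations. This paper is concerned with how fast that can be done.

The standard method uses the modularity theorem. One looks for the rational eigenvectors of the Hecke operators on a space of modular symbols, whose dimension is at least a constant times $N$ \cite{Cr}. For prime $N$, Cowan \cite{Co} combines supersingular isogeny graphs with sparse linear algebra, and obtains a probabilistic algorithm with running time $O(N^{2+\eps})$. We know of no smaller exponent for a method that is guaranteed to find every curve. We show that $\EE(N)$ can be computed deterministically in time
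\begin{equation}\label{main}
O\big(t(N)\,N^{1+\eps}\big),
\end{equation}
where $t(N)$ is the number of \'etale cubic algebras over $\Q$ whose discriminant divides $1944N$ (Theorem \ref{thm_main}). The factor $t(N)$ is $O(N^{1/3+\eps})$ for every $N$, and $O(\log N)$ on average. The problem is therefore solved in less than quadratic time for all conductors, and in nearly linear time for almost all of them. We do not prove a nearly linear bound for every $N$. By \eqref{main}, that would follow from the conjectured bound for the $3$-torsion in class groups of quadratic fields.

Our starting point, recalled in Section \ref{sec2}, is the classical reduction of the problem to Thue--Mahler equations
\[
F(x,y)=\pm\prod_{p|2N}p^{e_p},
\]
with $F$ a binary cubic form. It was used for conductor $11$ in \cite{ACHP}, and on a large scale by Bennett, Gherga and Rechnitzer \cite{BGR}; a related Diophantine approach is developed by von K\"anel and Matschke \cite{KM}. Such equations are usually solved by lowering an initial bound for the exponents with the help of lattices built from real and $p$-adic logarithms \cite{TW}. This is very efficient in practice. Its speed depends, however, on those lattices having no unexpectedly short vectors, which is checked in each example and is not known in general.

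In Section \ref{sec3} we solve the equation using only lattices of rank two. A solution of size $T$ approximates the roots of $F$, at the real place and at the primes dividing $2N$, with total precision about $T^{-3}$. Precision $T^{-2}$ is enough to recover it by lattice reduction. So we need only a coarse guess of how the precision is shared among the places, and the number of guesses is exponential in the number of primes and logarithmic in the number of digits. This division into classes goes back to Mahler \cite{Ma}, and it underlies Evertse's bound for the number of solutions \cite{Ev}. When there are no primes, the method amounts to the search by continued fractions of \cite{Pe}. What we add is a version which finds all solutions, small or large, in nearly linear time.

In Section \ref{sec4} we deduce \eqref{main}. Modularity enters there through the bound $O(N\log N)$ for the height of a curve of conductor $N$, due to Murty and Pasten \cite{MP}; see also von K\"anel \cite{vK}. We also bound the cost of tabulating all curves of conductor at most $X$.

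The last section treats prime conductors, for which a theorem of Mestre and Oesterl\'e \cite{MO} leaves only Thue equations to solve. Working with about $N^{1/2}$ digits, we confine the large solutions of each equation to about $N^{1/2}$ candidates, and we test these modulo a random prime. The resulting exponent is $5/6$ (Theorem \ref{thm_prime}). One can therefore decide whether a large prime is a conductor in less time than it takes to write down the Manin symbols of that level.

All results are unconditional, except for Remark \ref{r_cond}. We have not tried to optimize the constants, and we make no claim about performance in practice.

\section{Elliptic curves and binary cubic forms}\label{sec2}

We begin with our conventions. Time is measured in bit operations, and implied constants depend at most on $\eps$. We call a running time \emph{nearly linear} in $B$ if it is $O(B(\log B)^{O(1)})$. For inputs and precisions of $O(B)$ bits, the following operations take nearly linear time: integer arithmetic, extended gcd's and Hensel lifting \cite{GG}; complex radicals and logarithms \cite{Br}; and the reduction of a positive definite rational binary quadratic form, together with the change of basis \cite{Sch}. For $z=(x,y)\in\Z^2$ we put $\|z\|=\max(|x|,|y|)$, and we write $h(j)$ for the logarithmic height of $j\in\Q$.

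Let $A$ be an \'etale cubic algebra over $\Q$, with maximal order $\OO$ and discriminant $D$. By the Delone--Faddeev correspondence \cite[\S2]{BST}, each basis of $\OO/\Z$ lifts to elements $\omega_1,\omega_2\in\OO$ satisfying
\[
\omega_1\omega_2=-ad,\qquad \omega_1^2=-ac+b\omega_1-a\omega_2,\qquad \omega_2^2=-bd+d\omega_1-c\omega_2
\]
for some integers $a,b,c,d$. The form $F=ax^3+bx^2y+cxy^2+dy^3$ has discriminant $D$, and a change of basis acts on it, up to sign, by the corresponding substitution in $\mathrm{GL}_2(\Z)$. We call $F$ a \emph{maximal form}.

For $z=(x,y)$, let $g_z$ be the characteristic polynomial of $\theta_z=x\omega_1+y\omega_2$. The multiplication table gives
\begin{equation}\label{charpoly}
g_{(1,0)}(X)=X^3-bX^2+acX-a^2d.
\end{equation}
Since any primitive vector can be moved to $(1,0)$, it follows that $\disc g_z=DF(z)^2$. For $F(z)\ne0$ and an integer $u\ne0$, consider the elliptic curve
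\[
E_{z,u}:\quad Y^2=u^3g_z(X/u).
\]
The invariants of this equation are
\begin{equation}\label{inv}
c_4=16u^2H(z),\qquad \Delta=16u^6DF(z)^2,
\end{equation}
where $H=(b^2-3ac)x^2+(bc-9ad)xy+(c^2-3bd)y^2$ is the Hessian of $F$. The resultant of $F$ and $H$ is $\pm D^2$.

We represent each algebra by one \emph{reduced} form, whose coefficients are $O(|D|)$. For a field we take the canonical form of \cite{Be}, which is obtained from any equivalent form in polynomial time. Otherwise $D$ is $1$ or a fundamental discriminant, and we take $F=y(x^2+cxy+dy^2)$ with $c\in\{0,1\}$ and $c^2-4d=D$.

The next proposition is a version of the reduction used in \cite{BGR}.

\begin{prop}\label{p_param}
Every $E\in\EE(N)$ is isomorphic to a curve $E_{z,u}$ attached to a reduced maximal form $F$, where $D|1944N$, the integer $u$ is a square free divisor of $2N$ of either sign, $z$ is primitive, and every prime factor of $F(z)$ divides $2N$. Moreover
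\begin{equation}\label{height}
h(j(E))=6\log\|z\|+O(\log 2N).
\end{equation}
\end{prop}

\begin{proof}
Let $b_2,b_4,b_6,\Delta_E$ be the usual quantities attached to a minimal equation of $E$. Then $E$ is given by $Y^2=g(X)$ with $g=X^3+b_2X^2+8b_4X+16b_6$, and $\disc g=2^8\Delta_E$. Let $A=\Q[X]/(g)$. The class of $X$ lies in $\OO$, so it equals $n+u_0\theta_z$ with $n,u_0\in\Z$ and $z$ primitive. Hence
\begin{equation}\label{discE}
2^8\Delta_E=u_0^6DF(z)^2.
\end{equation}
All prime factors of $u_0F(z)$ therefore divide $2N$, and $E\simeq E_{z,u}$ with $u$ the square free part of $u_0$.

For any cubic algebra we have $v_2(D)\le3$, $v_3(D)\le5$, and $v_p(D)\le2$ for $p\ge5$. Let $p\ge5$. If $p\nmid N$ then $p\nmid D$ by \eqref{discE}. If $p\|N$, the inertia group at $p$ acts unipotently on $E[2]$, so it fixes a root of $g$ and $v_p(D)\le1$. Thus $D$ divides $2^33^5N=1944N$.

Finally $j(E)=256H(z)^3/(DF(z)^2)$ is a quotient of two sextic forms with nonzero resultant and coefficients $O(N^{O(1)})$. This gives \eqref{height}.
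\end{proof}

We also need to recognize quickly which of the curves $E_{z,u}$ have conductor $N$.

\begin{lemma}\label{l_cond}
Let $F,z,u$ satisfy the conditions of Proposition \ref{p_param}, with $\|z\|\le 2^B$ and $B\ge\log 8N$. Given the factorization of $N$, the conductor of $E_{z,u}$ and its equation \eqref{short} can be computed in time $O(B^{1+\eps}(\log 2N)^{O(1)})$.
\end{lemma}

\begin{proof}
By \eqref{inv} the curve has good reduction outside $2N$. Since $\gcd(H(z),F(z))$ divides $D^2$, the minimum of $v_p(c_4)$ and $v_p(\Delta)$ is bounded by an absolute constant. So \eqref{short} is obtained from $Y^2=X^3-27c_4X-54c_6$ by a bounded number of divisions for each $p|6N$.

Let $p|2N$. If $v_p(j)\ge0$, then $v_p(\Delta)\le3v_p(c_4)$, so $v_p(\Delta)$ is bounded and Tate's algorithm gives the exponent of the conductor in a bounded number of steps \cite[IV.9]{Si2}. If $v_p(j)<0$, the curve is the twist of a Tate curve by the character $\chi$ of $\Q_p(\sqrt{-c_4/c_6})$ \cite[V.5]{Si2}. The exponent is then $1$ if $\chi$ is unramified, and twice the conductor exponent of $\chi$ otherwise.
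\end{proof}

Let $n(D)$ be the number of \'etale cubic algebras of discriminant $D$, so that $t(N)=\sum_{D|1944N}n(D)$, the sum being over divisors of both signs. The cubic fields of discriminant $D_0f^2$, with $D_0$ fundamental, are classified by certain subgroups of index $3$ in the ring class group of conductor $f$ of $\Q(\sqrt{D_0})$ \cite{Ha}. The $3$-torsion of the class group of $\Q(\sqrt{D_0})$ has order $O(|D_0|^{1/3+\eps})$ by Ellenberg and Venkatesh \cite{EV}. Passing to the ring class group multiplies this order by $O(f^\eps)$, and there are $O(f^\eps)$ cyclic cubic fields of conductor $f$. Hence $n(D)\ll|D|^{1/3+\eps}$. We also have $\sum_{|D|\le Y}n(D)\ll Y$ by the Davenport--Heilbronn theorem \cite{BST}. Therefore
\begin{equation}\label{count}
t(N)\ll N^{1/3+\eps},\qquad \sum_{N\le X}t(N)\ll\sum_{|D|\le1944X}n(D)\frac{X}{|D|}\ll X\log X.
\end{equation}

The algorithm of Belabas \cite{Be} lists the reduced forms of all cubic fields with $|D|\le Y$ in time $O(Y^{1+\eps})$. For a single discriminant the following simple method is enough.

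\begin{lemma}\label{l_fields}
The reduced maximal forms of discriminant $D$ can be listed in time $O(|D|^{3/4+\eps})$.
\end{lemma}

\begin{proof}
We need only consider fields. Minkowski's theorem, applied to the projection of $\OO$ orthogonally to $1$, gives $\theta\in\OO\setminus\Z$ whose conjugates differ by $O(|D|^{1/4})$. After a translation its trace is $0$, $1$ or $2$. Its minimal polynomial $X^3+s_1X^2+s_2X+s_3$ then has $s_2\ll|D|^{1/2}$, and discriminant $k^2D$ with $k\ll|D|^{1/4}$. The discriminant is a quadratic polynomial in $s_3$ with leading coefficient $-27$. So running through $s_1,s_2,k$ yields $O(|D|^{3/4})$ polynomials.

We factor $D$ and all the numbers $k$ by trial division. The maximal order of each irreducible polynomial can then be computed in polynomial time \cite{BL}. We keep the orders of discriminant $D$, reduce their forms, and remove repetitions by sorting.
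\end{proof}

\section{Thue--Mahler equations and lattices of rank two}\label{sec3}

In this section $F$ is a maximal form, possibly reducible, and we prove the following result.

\begin{theorem}\label{thm_TM}
There are an absolute constant $C$ and a deterministic algorithm with the following property. Let $S$ be a set of $s$ primes, and let $B\ge2$ be such that the coefficients of $F$ and the product of the primes in $S$ are at most $2^B$ in absolute value. Given the roots of $F$ in $\mathbb{P}^1(\F_p)$ for $p\in S$, the algorithm finds all primitive $z\in\Z^2$ such that
\begin{equation}\label{TM}
|F(z)|=\prod_{p\in S}p^{e_p}\ \text{ for some }e_p\ge0,\qquad \|z\|\le2^B,
\end{equation}
in time $O(C^sB^{1+\eps})$. There are $O(C^s\log B)$ such vectors.
\end{theorem}

We first replace divisibility of $F(z)$ by membership in a lattice, as is customary when counting solutions of Thue equations \cite{St}. For maximal forms nothing is lost at the primes dividing $D$.

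\begin{lemma}\label{l_lattice}
The form $F$ is nonzero modulo every prime $p$. Let $\zeta\in\mathbb{P}^1(\F_p)$ be a root of $F$, and let $e\ge1$. Consider the primitive vectors $z$ which reduce to $\zeta$ and satisfy $p^e|F(z)$.

$\mathrm{(a)}$ If $\zeta$ is a multiple root and $e\ge2$, there are no such vectors.

$\mathrm{(b)}$ Otherwise they lie in a sublattice $\Lambda(p,\zeta,e)\subset\Z^2$ of index $p^e$, which can be computed in time nearly linear in $e\log p$ and the length of $F$.
\end{lemma}

\begin{proof}
Suppose that $p$ divides all the coefficients of $F$, or that $p^2|a$ and $p|b$. Then \eqref{charpoly} shows that $\omega_1/p$ is integral, which is impossible since $\OO$ is maximal. This proves the first claim. It also proves (a), after moving $z$ to $(1,0)$.

If $e=1$ we take the preimage in $\Z^2$ of the line $\zeta$. If $\zeta$ is simple, Hensel's lemma gives $F=LQ$ over $\Z_p$, with $L$ a primitive linear form vanishing at $\zeta$ and $Q$ not vanishing at $\zeta$. We then take the lattice defined by $L(z)\equiv0\pmod{p^e}$.
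\end{proof}

We put $\Lambda(p,\zeta,0)=\Z^2$, with no root needed in this case. For a positive definite quadratic form $q$ on $\R^2$ and a lattice $\Lambda$, let $\det_\Lambda q$ be the determinant of the Gram matrix of $q$ in a basis of $\Lambda$.

\begin{lemma}\label{l_short}
Let $b_1,b_2$ be a basis of $\Lambda$ which is reduced for $q$, and let $K\ge1$. If $z=n_1b_1+n_2b_2$ is primitive in $\Lambda$ and $q(z)\le K\sqrt{\det_\Lambda q}$, then $|n_1|,|n_2|\le2K$.
\end{lemma}

\begin{proof}
Put $q_i=q(b_i)$, so that $q_1\le q_2$. Since the basis is reduced,
\[
n_1^2q_1+n_2^2q_2\le2q(z)\le2K\sqrt{q_1q_2}.
\]
Hence $n_2^2\le2K$. If $n_2=0$ then $n_1=\pm1$. Otherwise $\sqrt{q_2}\le2K\sqrt{q_1}$, and so $n_1^2\le4K^2$.
\end{proof}

Let $\sigma_1,\sigma_2,\sigma_3$ be the homomorphisms $A\to\C$. With indices taken modulo $3$, define the linear forms $L_i(z)=\sigma_{i+1}(\theta_z)-\sigma_{i+2}(\theta_z)$. Setting $\delta=|D|^{1/2}\ge1$, we have
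\begin{equation}\label{Li}
L_1+L_2+L_3=0,\qquad |L_1L_2L_3|=\delta|F|,\qquad |\det(L_i,L_{i+1})|=\delta.
\end{equation}
For an integer $w\ge0$, consider the real quadratic form
\[
q_{i,w}=4^w|L_i|^2+|L_{i+1}|^2.
\]
Its matrix is the real part of a Hermitian matrix of determinant $4^w\delta^2$. Taking the real part of a $2\times 2$ Hermitian matrix does not decrease the determinant. So for $\Lambda\subset\Z^2$ we have
\begin{equation}\label{det}
\sqrt{\det\nolimits_\Lambda q_{i,w}}\ge2^w\delta\,[\Z^2:\Lambda].
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_TM}]
Let $n=s+1$, and let $C_0$ be a large absolute constant. The algorithm runs through the following data:
\begin{enumerate}
\item[(1)] a power of two $\mu$ with $1\le\mu\le C_0B$;
\item[(2)] integers $k_v\ge0$ for $v\in S\cup\{\infty\}$, with $\sum_v k_v\le6n$;
\item[(3)] an index $i\in\{1,2,3\}$, and a root $\zeta_p$ of $F$ modulo $p$ for each $p\in S$ with $k_p>0$.
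\end{enumerate}
Put $w=\lfloor k_\infty\mu/3n\rfloor$, and let $f_p\ge0$ be the least integer such that $p^{3nf_p}\ge2^{k_p\mu}$. We skip the data if some $\zeta_p$ is a multiple root with $f_p\ge2$. Otherwise we compute
\[
\Lambda=\bigcap_{p\in S}\Lambda(p,\zeta_p,f_p),
\]
a rational form $q$ with $\frac12q_{i,w}\le q\le2q_{i,w}$, and a basis $b_1,b_2$ of $\Lambda$ which is reduced for $q$. We then test the vectors $n_1b_1+n_2b_2$ with $|n_1|,|n_2|\le64$.

We show that every solution $z$ of \eqref{TM} is found. Choose $i$ so that $|L_i(z)|$ is the smallest of the three values. To simplify notation assume $i=1$, and put $T=|L_2(z)|$. The first relation in \eqref{Li} gives $T/2\le|L_3(z)|\le2T$. Define the nonnegative numbers
\[
\lambda_\infty=\log_2\frac{T}{|L_1(z)|},\qquad \lambda_p=e_p\log_2p,\qquad \lambda=\sum_v\lambda_v.
\]
By \eqref{Li} we have $2^\lambda=T^2|L_3(z)|/\delta$, so that
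\begin{equation}\label{total}
\frac{T^3}{2\delta}\le2^\lambda\le2T^3.
\end{equation}
In particular $\lambda=O(B)$. Let $\mu\ge1$ be the least power of two with $\lambda<2\mu$, so that $\mu\le\lambda+1$. Let $k_v=\lfloor3n\lambda_v/\mu\rfloor$, and let $\zeta_p$ be the reduction of $z$. These data are among those listed.

Since $k_v\mu/3n\le\lambda_v$, we have $w\le\lambda_\infty$ and $f_p\le e_p$. By Lemma \ref{l_lattice} the data are not skipped and $z\in\Lambda$. We also have $q_{1,w}(z)\le2T^2$. On the other hand,
\[
w+\sum_{p\in S}f_p\log_2p\ \ge\ \sum_v\frac{k_v\mu}{3n}-1\ \ge\ \lambda-\frac\mu3-1\ \ge\ \frac{2\lambda-4}{3}.
\]
Combining this with \eqref{det} and \eqref{total}, we obtain
\[
\sqrt{\det\nolimits_\Lambda q_{1,w}}\ \ge\ 2^{-4/3}\,\delta\Big(\frac{T^3}{2\delta}\Big)^{2/3}\ \ge\ \frac{T^2}4.
\]
Therefore $q(z)\le4T^2\le32\sqrt{\det_\Lambda q}$. As $z$ is primitive in $\Z^2$, it is primitive in $\Lambda$, and Lemma \ref{l_short} shows that it is one of the vectors tested.

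It remains to bound the running time. There are $O(\log B)$ choices in (1), at most $\binom{7n}{n}\le2^{7n}$ in (2), and at most $3^n$ in (3). This gives the bound for the number of solutions.

Fix one choice. We have $w\le2\mu$ and $[\Z^2:\Lambda]\le2^{2\mu}\prod_{p\in S}p$. So a basis of $\Lambda$ with $O(B)$ bits is obtained from Lemma \ref{l_lattice} and the Chinese remainder theorem. The eigenvalues of $q_{i,w}$ lie between $2^{-O(B)}$ and $2^{O(B)}$. To construct $q$ it is therefore enough to know the conjugates of $\omega_1,\omega_2$ to $O(B)$ bits, and these are given by Cardano's formula. The reduction of $q$ takes nearly linear time, and the vectors tested have $O(B)$ bits. To decide whether $F(z)\ne0$ is a product of primes in $S$, we square $\prod_{p\in S}p$ repeatedly modulo $F(z)$, and check whether $0$ is reached within $O(\log B)$ steps. Thus each choice costs $O(n^{O(1)}B^{1+\eps})$.
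\end{proof}

\begin{remark}
For $A=\Q^3$ we have $F=xy(x+y)$, and \eqref{TM} is the $S$-unit equation over $\Q$. Stewart and Yu \cite{SY} proved that coprime positive integers with $a+b=c$ and radical $N$ satisfy $\log c\ll N^{1/3}(\log N)^3$, with an effective constant. Given the prime factors of $N$, Theorem \ref{thm_TM} therefore finds all such triples in time $O(N^{1/3+\eps})$.
\end{remark}

\section{Curves of given conductor}\label{sec4}

Murty and Pasten \cite{MP} showed that the Faltings height of $E\in\EE(N)$ is $O(N\log N)$, with an explicit constant. The height of the $j$-invariant is bounded linearly in terms of the Faltings height \cite{Si1}. Hence
\begin{equation}\label{MP}
h(j(E))\ll N\log N\qquad\text{for }E\in\EE(N),
\end{equation}
with an effective absolute constant. We can now prove the main result.

\begin{theorem}\label{thm_main}
$\mathrm{(a)}$ There is a deterministic algorithm which computes $\EE(N)$ in time $O(t(N)N^{1+\eps})$, and hence in time $O(N^{4/3+\eps})$.

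$\mathrm{(b)}$ There is a deterministic algorithm which computes $\EE(N)$ for all $N\le X$ in total time $O(X^{2+\eps})$.

$\mathrm{(c)}$ There is a probabilistic algorithm, whose output is always correct, which lists all curves of conductor at most $X$ with $h(j)\le h_0$ in expected time $O((Xh_0)^{1+\eps})$, for any $h_0\ge1$.
\end{theorem}

\begin{proof}
(a) We factor $N$ by trial division, and let $S$ be the set of primes dividing $2N$. Note that $C^{|S|}\ll N^\eps$ for every fixed $C$. By Lemma \ref{l_fields} we list the $t(N)$ reduced maximal forms with $D|1944N$ in time $O(N^{3/4+\eps})$. By Proposition \ref{p_param} and \eqref{MP}, each curve in $\EE(N)$ is some $E_{z,u}$, where $z$ solves \eqref{TM} for one of these forms, and $B$ is a suitable constant multiple of $N\log 2N$.

For each form we find its roots modulo the primes of $S$ by trying all residues, and we apply Theorem \ref{thm_TM}. This takes time $O(N^{1+\eps})$ and produces $O(N^\eps)$ vectors $z$. For each of them, and each of the $2^{|S|+1}$ values of $u$, we apply Lemma \ref{l_cond}. We keep the curves of conductor $N$, and remove repetitions by sorting. The total time is $O(t(N)N^{1+\eps})$, and the second bound follows from \eqref{count}.

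(b) Sum the bound in (a) over $N\le X$, using \eqref{count}.

(c) We factor all $N\le X$ by a sieve, and list all reduced maximal forms with $|D|\le1944X$ by \cite{Be}. For each $N$ we proceed as in (a), with two changes. By \eqref{height} we may take $B=O(h_0+\log X)$. The roots modulo $p$ are found by probabilistic factorization, in expected time polynomial in $\log p$ \cite{GG}. The cost for a given $N$ is then $O(t(N)X^\eps h_0^{1+\eps})$, and we conclude by \eqref{count}.
\end{proof}

\begin{corollary}
For $0<\eta<1$, the set $\EE(N)$ is computed in time $O(X^{1+\eta+\eps})$ for all $N\le X$ with $O(X^{1-\eta}\log X)$ exceptions. In particular it is computed in time $O(N^{1+\eps})$ for a set of $N$ of density one.
\end{corollary}

\begin{proof}
By \eqref{count}, there are $O(X^{1-\eta}\log X)$ integers $N\le X$ with $t(N)>X^\eta$. For the same reason, $t(N)\le(\log N)^2$ for a set of $N$ of density one.
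\end{proof}

\begin{remark}\label{r_cond}
Any bound $O(|D_0|^{\kappa+\eps})$ for the $3$-torsion of quadratic class groups replaces the exponent $4/3$ by $1+\kappa$, and conjecturally one may take $\kappa=0$. Under the $abc$ conjecture we have $h(j(E))\ll\log N$, so part (c) gives the complete table of curves of conductor at most $X$ in expected time $O(X^{1+\eps})$. This matches the upper bound of Duke and Kowalski \cite{DK} for the number of such curves.
\end{remark}

\noindent{\bf An example.} Let $N=11$ and $D=-44$. We use the form $F=x^3+x^2y+xy^2-y^3$, whose Hessian is $H=-2x^2+10xy+4y^2$. The three curves of conductor $11$ come from the following vectors, with $u=\pm2$.

\begin{center}\small
\begin{tabular}{c c c c}
$z$ & $F(z)$ & $H(z)$ & $j$\\ \hline\noalign{\smallskip}
$(0,1)$ & $-1$ & $4$ & $-2^{12}/11$\\
$(4,3)$ & $11^2$ & $4\cdot31$ & $-2^{12}\,31^3/11^5$\\
$(56,103)$ & $1$ & $4\cdot23461$ & $-2^{12}\,23461^3/11$
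\end{tabular}
\end{center}

\noindent For the second vector the precision is concentrated at $11$. We have $F\equiv(x-5y)(x+3y)^2\pmod{11}$, the simple root lifts to $82$ modulo $11^2$, and $(4,3)$ is a shortest vector of the lattice $x\equiv82y\pmod{11^2}$. For the third vector all the precision is at infinity, and $56/103$ is a convergent of the real root $0.543689\ldots$ of $F$.

\section{Curves of prime conductor}\label{sec5}

In this section $N$ is a large prime. The bound \eqref{MP} does not exclude a curve whose equation has about $N\log N$ digits, so a sublinear running time must allow for the length of the output.

\begin{theorem}\label{thm_prime}
$\mathrm{(a)}$ There is a probabilistic algorithm, whose output is always correct, which computes $\EE(N)$ for prime $N$ in expected time $O\big(N^\eps(N^{5/6}+L)\big)$, where $L$ is the length of the output.

$\mathrm{(b)}$ Whether $\EE(N)$ is empty can be decided in expected time $O(N^{5/6+\eps})$, with probability of error $O(N^{-3})$.
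\end{theorem}

By Setzer \cite{Se}, curves of prime conductor $N>17$ with a rational point of order two exist only when $N-64$ is a square, and there are then exactly two, given by explicit equations. By Mestre and Oesterl\'e \cite{MO}, all other curves of prime conductor $N>37$ have $\Delta_E=\pm N$. For these the algebra $A$ is a field, and \eqref{discE} shows that $E\simeq E_{z,u}$ with
\begin{equation}\label{thue}
D\in\{\pm N,\pm4N\},\qquad F(z)\,|\,16,\qquad u\in\{\pm1,\pm2\}.
\end{equation}

Fix a reduced form $F$ of this kind, and write $A=\Q(\alpha)$ with $\alpha=-\omega_1/a$, so that $F(\alpha,1)=0$. The fractional ideal $\fa=\OO+\alpha\OO$ has norm $1/|a|$ and $\Z$-basis $1,\alpha,a\alpha^2$. The element $\xi=x-\alpha y$ has norm $F(z)/a$. Hence $F(z)|16$ if and only if $\xi$ generates one of the $O(1)$ ideals $\fc=\fa\fb$, with $\fb$ integral of norm dividing $16$.

\subsection{Units and principal ideals}
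For $\gamma\in A^\times$ put
\[
\Log\gamma=\big(\log|\sigma_i\gamma|-\tfrac13\log|\Nm\gamma|\big)_{i=1,2,3}.
\]
These vectors span a space $\HH$ whose dimension is the unit rank $r\in\{1,2\}$. The units give a lattice in $\HH$, whose nonzero vectors have length $\gg1$. By the class number formula and Landau's bound for the residue of $\zeta_A$, its covolume is $O(R)$, where $R=N^{1/2}\log^2N$.

The next lemma is proved by walking through reduced ideals, a technique developed in \cite{Bu} and \cite{Sf}. We include the argument because we need the units written out in full.

\begin{lemma}\label{l_units}
In time $O(N^{1/2+\eps})$ one can compute fundamental units $\eta_i$, $1\le i\le r$, decide whether $\fc$ is principal, and if so compute a generator $\beta$. They satisfy $|\Log\eta_i|\ll R$ and $|\Log\beta|\ll R$. If $r=2$, then also $|\Log\eta_1|\ll R^{1/2}$ and
\begin{equation}\label{orth}
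|\Log(\eta_1^{n_1}\eta_2^{n_2})|\gg|n_1|\,|\Log\eta_1|+|n_2|\,|\Log\eta_2|.
\end{equation}
\end{lemma}

\begin{proof}
Divide $\HH$ into cells of side $1$. We first explain how to find the generators $\beta$ of $\fc$ for which $\Log\beta$ lies in a given connected union of $k\le N$ cells containing the origin.

For the center $v$ of a cell, put $\|\gamma\|_v=\max_ie^{-v_i}|\sigma_i\gamma|$. By Minkowski's theorem, lattice reduction for this norm gives a nonzero $\gamma_v\in\fc$ with $\|\gamma_v\|_v^3\ll|D|^{1/2}\Nm\fc$. Since $|\Nm\gamma_v|\ge\Nm\fc$, we have $\log|\sigma_i\gamma_v|=v_i+O(\log N)$. The ideal $\fc_v=\gamma_v^{-1}\fc$ is the inverse of an integral ideal of norm $O(N^{1/2})$, so it has a basis with $O(\log N)$ bits. We store only $\fc_v$ and approximations to the numbers $\log|\sigma_i\gamma_v|$. For an adjacent cell $v'$, the quotient $\gamma_{v'}/\gamma_v$ has $O(\log N)$ bits, and we find and record it by reducing $\fc_v$ for the corresponding norm. It suffices to compute all logarithms to within $N^{-10}$.

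A generator $\beta$ in the cell $v$ satisfies $\|\beta\|_v\ll(\Nm\fc)^{1/3}$, whereas $\|\gamma\|_v\ge(\Nm\fc)^{1/3}$ for every nonzero $\gamma\in\fc$. So $\beta/\gamma_v$ is a combination with bounded coefficients of a reduced basis of $\fc_v$, and we recognize it by its norm. Scanning the $k$ cells therefore takes time $O(kN^\eps)$. Any one of the generators found is a product of at most $k+1$ numbers with $O(\log N)$ bits. It can be written out in time $O(kN^\eps)$ by multiplying along a binary tree.

We apply this first to the ideal $\OO$. If $r=1$, we scan an interval of length $O(R)$, and take for $\eta_1$ a unit other than $\pm1$ which is nearest to the origin. If $r=2$, we scan a disc of radius $O(R^{1/2})$. We take for $\eta_1$ a unit other than $\pm1$ such that $\rho=|\Log\eta_1|$ is within a factor $1.01$ of the minimum. Next we scan the rectangle spanned by $\Log\eta_1$ and a perpendicular vector of length $O(R/\rho)$. It meets $O(R)$ cells. Among the units found outside the line $\R\Log\eta_1$, we take for $\eta_2$ one which is nearest to that line. Then $\eta_1,\eta_2$ are fundamental. The component of $\Log\eta_2$ along the line is $O(\rho)$, and its perpendicular component is $\gg\rho$, which gives \eqref{orth}.

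In both cases the last region scanned contains a fundamental domain for the unit lattice. Scanning it again for $\fc$ finishes the proof.
\end{proof}

\subsection{Large solutions}
Put $M=\lceil N^{1/2}\rceil$, and let $B=O(N\log N)$ be as in the proof of Theorem \ref{thm_main}(a). For an integer vector $n$ we write $\eta^n=\prod_{i\le r}\eta_i^{n_i}$.

\begin{lemma}\label{l_large}
Assume that $\fc=\beta\OO$. In time $O(N^{1/2+\eps})$ one can list $O(B/M)$ vectors $n$, all satisfying $|\Log(\beta\eta^n)|\ll B$, with the following property. If $x-\alpha y$ generates $\fc$ and $2^M\le\|z\|\le2^B$, then $x-\alpha y=\pm\beta\eta^n$ for some $n$ in the list.
\end{lemma}

\begin{proof}
Let $z$ be such a vector, and put $\xi=x-\alpha y$ and $\alpha_i=\sigma_i\alpha$. A direct computation gives $L_i(z)=-a(\alpha_{i+1}-\alpha_{i+2})\sigma_i\xi$. We treat separately the three possibilities for the smallest of the $|L_i(z)|$, so assume it is $|L_1(z)|$. By \eqref{Li} the other two are at least $\|z\|N^{-O(1)}$, and the product of all three is $O(N^{1/2})$. Hence $|L_1(z)/L_3(z)|\le2^{-2M}$. Setting
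\[
\varphi(\gamma)=\frac{(\alpha_1-\alpha_3)\,\sigma_2\gamma}{(\alpha_1-\alpha_2)\,\sigma_3\gamma},
\]
we have $\varphi(\xi)=-L_2(z)/L_3(z)$, and therefore $|\varphi(\xi)-1|\le2^{-2M}$. If $r=1$ then $\sigma_1$ must be the real embedding, because the two complex embeddings give equal values of $|L_i(z)|$. In that case $|\varphi(\gamma)|=1$ for all $\gamma\in A^\times$.

Define an affine function $\Phi(n)=\tau_0+\tau_1n_1+\tau_2n_2$ on $\R^2$ by
\begin{align*}
\tau_0&=\log|\varphi(\beta)|,& \tau_i&=\log|\sigma_2\eta_i/\sigma_3\eta_i| &&\text{if }r=2,\\
\tau_0&=\arg\varphi(\beta),& \tau_1&=\arg(\sigma_2\eta_1/\sigma_3\eta_1),\quad \tau_2=2\pi &&\text{if }r=1.
\end{align*}
By Lemma \ref{l_units}, we have $\xi=\pm\beta\eta^n$ for an integer point $n$ of the convex polygon
\[
\Omega=\big\{n\in\R^2:\ |\Phi(n)|\le2^{-M},\ \ |n_i|\,|\Log\eta_i|\le C_1B\text{ for }i\le r\big\},
\]
with $C_1$ a suitable constant. In both cases the points of $\Omega$ have coordinates $O(B)$. We compute the $\tau_i$ to within $2^{-3M}$, which takes time $O(N^{1/2+\eps})$, and we use rational approximations in the definition of $\Omega$. This affects none of the estimates. The required list is $\Omega\cap\Z^2$.

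Let $\eta\ne\pm1$ be a unit. Since $\eta^2\notin\Q$, the quotient $\sigma_2\eta/\sigma_3\eta$ is different from $\pm1$, and Liouville's inequality gives
\begin{equation}\label{liou}
\big|\sigma_2\eta/\sigma_3\eta\pm1\big|\ge\exp(-C_2|\Log\eta|).
\end{equation}
If $r=2$, we apply this to $\eta_1$ and use $|\Log\eta_1|\ll N^{1/4}\log N$, obtaining $|\tau_1|\ge2^{-M/4}$. If $r=1$, we have $\tau_2=2\pi$. So in both cases the quadratic form
\[
q(n)=4^M(\tau_1n_1+\tau_2n_2)^2+B^{-2}(n_1^2+n_2^2)
\]
has determinant at least $2^M$. Let $b_1,b_2$ be a basis of $\Z^2$ which is reduced for $q$. In the metric defined by $q$, the lines $kb_2+\R b_1$ with $k\in\Z$ are at distance $\gg2^{M/4}$ from each other, while $\Omega$ has diameter $O(1)$. Hence at most one of these lines meets $\Omega$. We find it, together with the range of its integer points lying in $\Omega$, in time nearly linear in $M$.

Finally, let $n\ne n'$ be points of $\Omega\cap\Z^2$. The unit $\eta=\eta^{n-n'}$ is not $\pm1$; for $r=1$ this is because $n_1=n_1'$ would force $n_2=n_2'$. The quotient $\sigma_2\eta/\sigma_3\eta$ is within $O(2^{-M})$ of $\pm1$, so \eqref{liou} gives $|\Log\eta|\gg M$. We also have $|\Log\eta|\ll B$. As the points of $\Omega\cap\Z^2$ are collinear, there are $O(B/M)$ of them.
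\end{proof}

\subsection{Proof of Theorem \ref{thm_prime}}
We write down the curves of Setzer if they exist. By Lemma \ref{l_fields}, we list the $O(N^{1/3+\eps})$ cubic fields allowed by \eqref{thue} in time $O(N^{3/4+\eps})$. For each field, the curves with $\|z\|\le2^M$ are found in time $O(N^{1/2+\eps})$ by Theorem \ref{thm_TM} with $S=\{2\}$, followed by Lemma \ref{l_cond}. For the remaining curves, Lemmas \ref{l_units} and \ref{l_large} produce $O(N^{1/2+\eps})$ candidates $\xi=\beta\eta^n$ for each field, within the same time. Write
\[
\xi=x-y\alpha+x'a\alpha^2,\qquad x,y,x'\in\Z.
\]
These integers have $O(B)$ bits, so we cannot afford to compute them for every candidate. But once $\beta$ and the $\eta_i^{\pm1}$ have been reduced modulo an integer of size $N^{O(1)}$, their residues are found in time $O(N^\eps)$ for each candidate.

Suppose that $x'=0$, and put $z=(x,y)$. Then $F(z)|16$, so $z$ is primitive unless $x$ and $y$ are both even. For $u\in\{\pm1,\pm2\}$, the equation of $E_{z,u}$ has discriminant $\pm2^kN$ with $k$ bounded. So $E_{z,u}$ has conductor $N$ exactly when it has good reduction at $2$. Since $k$ is bounded, this depends only on the coefficients of the equation modulo $2^{k_0}$, for an absolute constant $k_0$. It can therefore be tested from $z$ modulo $2^{k_0}$.

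We now choose a prime $\ell$ uniformly at random in $[N^5,2N^5]$. We retain a candidate only if $x'\equiv0\pmod\ell$, if $x$ and $y$ are not both even, and if the test modulo $2^{k_0}$ succeeds for some $u$. Up to this point the expected time is $O(N^{5/6+\eps})$. Every candidate which gives a curve of conductor $N$ is retained, and every retained candidate with $x'=0$ gives such a curve. A nonzero $x'$ has $O(N)$ prime factors in $[N^5,2N^5]$, and there are $O(N^{5/6+\eps})$ candidates. So the probability that some candidate with $x'\ne0$ is retained is $O(N^{-3})$. This proves (b).

For (a), we compute each retained $\xi$ exactly, and discard it if $x'\ne0$. Such a candidate costs $O(N^{1+\eps})$, so the expected total cost of the discarded ones is negligible. If $x'=0$, then by \eqref{orth} the number $\xi$ and the equations of the resulting curves are computed in time
\[
O\big(N^\eps(N^{1/2}+|\Log\xi|)\big).
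\]
By \eqref{height} we have $|\Log\xi|\ll h(j)+\log N$, and $h(j)$ is bounded by a constant times the length of the equation \eqref{short}. Each curve arises from only $O(1)$ candidates, since it determines the field $A$, and its $j$-invariant leaves at most six choices for $(x:y)$. Summing over the curves, we find that this last stage takes time $O(N^\eps(N^{5/6}+L))$, which proves (a). \qed

\end{document}
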